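\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\mathrm{d}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Td}{\mathcal{T}^d}
\newcommand{\Div}{\mathrm{div}_x}

\begin{document}

\title{Viscosity solutions of the Euler system with smooth initial data are not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the vanishing viscosity limit does not select a unique solution of the isentropic Euler system. For every adiabatic exponent $\gamma>1$ we construct $C^\infty$ initial data, containing vacuum, that admit a continuum of viscosity solutions. These are generated by classical solutions of the unforced Navier--Stokes system whose data have positive density and converge in $C^\infty$. Neither the density nor the momentum is observable. Even for one fixed approximation of the data, the limit depends on the sequence of viscosity coefficients. The main tool is an asymptotically sharp lower bound on the energy dissipated by a supersonic front.
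\end{abstract}

\section{Introduction}

The energy inequality does not make weak solutions of the multidimensional isentropic Euler system unique. Convex integration yields infinitely many admissible solutions for certain Lipschitz data \cite{CDK}, for certain smooth data \cite{CKMS}, and for a dense set of data \cite{BM}. The traditional remedy is to retain only the limits of viscous flows.

This remedy works in several situations. Bianchini and Bressan \cite{BB} identified the limit of the artificial viscosity approximation for one--dimensional data of small total variation. For the Navier--Stokes system with density dependent viscosity, Kang and Vasseur \cite{KV} proved uniqueness of small shocks, and Chen, Kang and Vasseur \cite{CKV} treated small $BV$ solutions. Chen, Cheng, Vasseur and Wang \cite{CCVW} recently obtained small planar shocks as limits of nearly planar two--dimensional flows. For large one--dimensional data, the theorem of Chen and Perepelitsa \cite{CP} gives strong convergence, but only along a subsequence.

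On the negative side, vanishing diffusivity may fail to select a solution of the transport equation with a rough drift \cite{CCS}. The unforced incompressible Euler system in the plane is ill posed for unbounded vorticity \cite{Choi,Coi,HQSZ}. These examples start from non--smooth velocity fields.

Feireisl, Luk\'a\v cov\'a--Medvid'ov\'a, Schneider and She \cite{FLSS} call any Young measure generated in the inviscid limit of the Navier--Stokes system a \emph{viscosity solution}. They call a function of the state variables \emph{observable} if all viscosity solutions assign it the same expectation, and they show how to compute observables. Their work leaves three questions open.
\begin{itemize}
\item Is the viscosity solution unique?
\item If it is not, are at least the density and the momentum observable?
\item Does the limit really depend on the approximation of the data, on the shear viscosities, or on the bulk viscosities?
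\end{itemize}
We answer the first two questions in the negative, for smooth data, and we show that all three dependencies occur. We know of no earlier example of two different inviscid limits of the unforced isentropic Navier--Stokes system with the same smooth limit data.

The construction is one--dimensional and rests on the two possible fates of a cold converging cloud of gas.
\begin{itemize}
\item {\bf Explosion.} Left alone, the cloud contracts until its pressure becomes large. It then throws matter outwards.
\item {\bf Inelastic collapse.} If a much lighter body hits it during the contraction, a front sweeps through it. Almost all of its energy is dissipated, and nothing significant is thrown out.
\end{itemize}
We arrange infinitely many clouds so that the matter thrown out by one cloud hits the next larger one. Then every other cloud explodes. If the chain is cut after $n$ members, the outcome depends on the parity of $n$, although the truncated data converge in $C^\infty$.

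The idea of an infinite chain of alternating hits and misses is due to Bressan and Nguyen \cite{BN}, who used it for sticky particles in two dimensions. It does not apply to sticky particles on a line. Here it is the pressure that makes it work.

The main difficulty is to prove that the second scenario is really inelastic. The energy inequality alone would allow momentum to pass through the gas without loss, as in Newton's cradle. We exclude this at the level of the viscous equations: a disturbance entering a smooth flow of density $\bar\vr$ at a highly supersonic speed $g$ must dissipate energy at a rate of at least $\frac12(1-\ep)\bar\vr g^3$. This is asymptotically the rate of a strong shock. Nothing is assumed about the flow behind the front.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{M} states the main results.
\item Section \ref{L} collects properties of one--dimensional inviscid limits.
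\item Section \ref{F} proves the estimate for supersonic fronts.
\item Section \ref{I} constructs the initial data.
\item Section \ref{C} analyzes the chain of collisions.
\item Section \ref{P} completes the proofs.
\end{itemize}

\section{Euler and Navier--Stokes systems, main results}\label{M}

On the flat torus $\Td=(\mathbb R/\mathbb Z)^d$, $d=2,3$, we consider the Navier--Stokes system
\begin{equation}\label{NS}
\begin{gathered}
\partial_t\vr+\Div(\vr\vu)=0,\qquad
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla_x\vr^\gamma=\Div\mathbb S,\\
\mathbb S=\mu\Big(\nabla_x\vu+\nabla_x\vu^t-\frac2d\Div\vu\,\mathbb I\Big)+\lambda\,\Div\vu\,\mathbb I,
\end{gathered}
\end{equation}
with constant coefficients $\mu>0$, $\lambda\ge0$. The Euler system corresponds to $\mathbb S=0$. A constant in front of the pressure can be removed by scaling. We write
\[
\alpha=\frac{\gamma-1}{2},\qquad c=\sqrt\gamma\,\vr^\alpha,\qquad \nu=2\Big(1-\frac1d\Big)\mu+\lambda .
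\]
The following notions are taken from \cite[Section 2.2]{FLSS}.

\begin{Definition}[{\bf Viscosity solutions, observables}]
A \emph{regular approximation} of finite energy data is a sequence of data in $W^{3,2}$, each with density bounded away from zero, that converges weakly in $L^1$ and whose total energies converge to that of the data.

A \emph{viscosity solution} is a Young measure $\mathcal V$ on $(0,T)\times\Td$ generated by $[\vr_n,\vr_n\vu_n]$, where $[\vr_n,\vu_n]$ are finite energy weak solutions of \eqref{NS} with $\mu_n\searrow0$, $\lambda_n\to0$, starting from a regular approximation.

A function $B$ is \emph{observable} if $\langle\mathcal V;B\rangle$ is the same for all viscosity solutions with the given data.
\end{Definition}

All our flows have the form $\vr=\vr(t,x_1)$, $\vu=u(t,x_1)\mathbf e_1$. They solve
\begin{equation}\label{1D}
\vr_t+(\vr u)_x=0,\qquad (\vr u)_t+(\vr u^2+\vr^\gamma)_x=\nu u_{xx}.
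\end{equation}
For smooth data with positive density, either periodic or equal to a constant state outside a compact set, this system has a unique global smooth solution \cite{Kan,AKM}.

\begin{Theorem}[{\bf Non--uniqueness of viscosity solutions}]\label{T1}
Let $\gamma>1$ and $d=2,3$. There exist numbers $\bar\nu_n\searrow0$ and data with $\vr_0\ge0$, $\vr_{0,n}>0$ and
\[
[\vr_{0,n},\vr_{0,n}^\alpha,\vu_{0,n}]\to[\vr_0,\vr_0^\alpha,\vu_0]\quad\text{in }C^\infty(\Td),
\]
such that the following holds for any $T>1$. Let $[\vr_n,\vu_n]$ be the global classical solution of \eqref{NS} with the data $[\vr_{0,n},\vu_{0,n}]$ and any coefficients $\mu_n\searrow0$, $\lambda_n\ge0$ for which $\nu_n\le\bar\nu_n$.
\begin{itemize}
\item[{\bf (i)}] On $[0,1)\times\Td$, the whole sequence converges locally uniformly to a smooth solution of the Euler system.
\item[{\bf (ii)}] Let $\mathcal V^0$ and $\mathcal V^1$ be generated by subsequences with even and odd indices, respectively. Then their expected densities are different, and so are their expected momenta. In particular, neither the density nor the momentum is observable.
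\item[{\bf (iii)}] The data $[\vr_0,\vr_0\vu_0]$ admit a continuum of viscosity solutions with pairwise different expected densities. Each is generated by classical solutions whose data converge in $C^\infty$.
\end{itemize}
\end{Theorem}

\begin{Theorem}[{\bf Dependence on the viscosities}]\label{T2}
There is one subsequence of the data $[\vr_{0,n},\vu_{0,n}]$, and there are $\mu_k\searrow0$, $\mu_k'\searrow0$, $\lambda_k\to0$, with the following property. The viscosity solution generated from these data with the coefficients $(\mu_k,0)$ has a different expected density from the one generated with $(\mu_k',0)$, and from the one generated with $(\mu_k,\lambda_k)$.
\end{Theorem}

On the real line, the limits can be identified as weak solutions. Thus strong compactness does not restore uniqueness.

\begin{Theorem}[{\bf Two strong limits on the line}]\label{T3}
For every $\gamma>1$ there are $C^\infty$ data on $\mathbb R$, equal to a constant state $[\vr_\infty,0]$ with $\vr_\infty>0$ outside a compact set, with the following property. Two sequences of classical solutions of \eqref{1D}, with $\nu\to0$ and with data converging to the given ones in $C^\infty$, have densities and momenta that converge almost everywhere to two different finite energy entropy solutions of the Euler system.
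\end{Theorem}

In \cite{FLSS}, a sequence is called \emph{S--convergent} for the Ces\`aro method if the measures $\frac1N\sum_{n\le N}\delta_{[\vr_n,\vr_n\vu_n](t,x)}$ converge in the $1$--Wasserstein distance, integrated in $(t,x)$. Such averaging does not remove the ambiguity.

\begin{Corollary}[{\bf S--limits}]\label{C1}
For the data of Theorem \ref{T1} there are viscosity solutions $\mathcal V^0\ne\mathcal V^1$ such that every convex combination of them is the Ces\`aro S--limit of a sequence of classical solutions of \eqref{NS}, with vanishing viscosities and data converging in $C^\infty$. Another such sequence has no Ces\`aro S--limit.

The same holds, on sufficiently fine meshes, for any numerical method that converges in $L^1$ to classical solutions at fixed viscosity. The viscosity finite volume method is an example, see \cite[Section 5.2]{FLSS}.
\end{Corollary}

\section{Inviscid limit in Lagrangian coordinates}\label{L}

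We solve \eqref{1D} on $\mathcal I=[-\frac14,\frac14]$ or on $\mathcal I=[-\frac14,\infty)$, with $u=0$ on $\partial\mathcal I$. Data are \emph{admissible} if $\vr_0>0$ and the even extension of $\vr_0$ and the odd extension of $u_0$ across $\partial\mathcal I$ are smooth. On the half--line we also require that they equal $[\vr_\infty,0]$ for large $x$. Reflection produces solutions on $\mathbb R/\mathbb Z$ and on $\mathbb R$, respectively.

Let $m\ge0$ be the mass coordinate and $X(t,m)$ the particle path. Put $v=1/\vr$, $p=v^{-\gamma}$ and $e=pv/(\gamma-1)$. Then
\[
X_t=u,\qquad X_m=v,\qquad u_t+P_m=0,\qquad P=p-\nu\frac{u_m}{v}.
\]
We introduce the dissipated energy, the first two time primitives of the stress, and the free flight:
\[
D(t)=\int_0^t\!\!\int\nu\frac{u_m^2}{v},\qquad \Pi=\int_0^tP,\qquad S=\int_0^t\Pi,\qquad X^0=X(0,\cdot)+tu_0 .
\]
They satisfy the classical identities, cf. \cite{AKM},
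\begin{equation}\label{id}
\Pi=\int_0^tp-\nu\log\frac v{v_0},\qquad \Pi_m=u_0-u,\qquad S_m=X^0-X .
\end{equation}

\subsection{Passing to the limit}

Fix admissible data and let $t\in[0,2]$. The energy balance, taken relative to the far state on the half--line, gives bounds independent of $\nu$ for $D$, for $u$ in $L^\infty_tL^2_m$, and for $v,e$ in $L^\infty_tL^1_{m,\rm loc}$. In particular, the oscillation of $\Pi$ in $m$ is locally bounded. For a cut--off function $\chi(m)\ge0$,
\begin{equation}\label{vir}
\frac{\D}{\D t}\int\chi v\Pi=\int\chi\big(pv-\nu u_m+u(u-u_0)\big)-\int\chi'u\Pi .
\end{equation}
Jensen's inequality bounds $\int\chi v$ from below, so Gronwall's lemma bounds $\Pi$ locally.

Hence, along a subsequence $\nu\to0$, the paths $X$ converge in $C_tL^2_{m,\rm loc}$, the functions $S$ converge locally uniformly, and the monotone functions $D$ converge almost everywhere. We call the result an \emph{inviscid limit}. We denote it by the same letters and take $D$ right--continuous.

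The limit $X(t,\cdot)$ is non--decreasing, and $S_m=X^0-X$. Moreover, $\nu\log v\to0$ in $L^\infty_tL^1_{m,\rm loc}$. By \eqref{id} and the continuity of $S$,
\begin{equation}\label{pos}
S(\cdot,m)\ \text{is non--negative, non--decreasing and convex for every }m .
\end{equation}

\subsection{Explosion of a compressed cloud}

Let $\mm=m_+-m_->0$, and let $x_c(t)$ be the mean of $X^0(t,\cdot)$ over $[m_-,m_+]$. Set
\begin{equation}\label{A}
A(t,m)=S(t,m)+\int_m^{m_+}(X^0-x_c)=S(t,m_+)+\int_m^{m_+}(X-x_c),
\end{equation}
and let $J(t)$ be the mean of $A(t,\cdot)$ over $[m_-,m_+]$.

\begin{Lemma}[{\bf Explosion}]\label{Lex}
Every inviscid limit satisfies $J>0$ and $J''\ge c_\gamma(\mm^2/J)^\gamma$. Consequently, if $J(t_0)\le J_0$, then
\[
J(t)\ge c_1(t-t_0)\quad\text{for }t\ge t_0+C_1 .
\]
The constants $c_1,C_1>0$ depend only on $\gamma$, $J_0$ and a lower bound for $\mm$.
\end{Lemma}

\begin{proof}
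For $\nu>0$ we have $A_{mm}=-v$ and $A(m_\pm)=S(m_\pm)\ge-o(1)$. Therefore
\[
J+o(1)\ge\frac1{2\mm}\int_{m_-}^{m_+}(m-m_-)(m_+-m)\,v\,\D m .
\]
Jensen's inequality on the middle third of the interval shows that the mean of $p$ is at least $c_\gamma(\mm^2/(J+o(1)))^\gamma$. By \eqref{id}, this mean differs from $J''$ by a term that vanishes in distributions. The differential inequality follows.

While $0<J\le2J_0$, the second derivative is bounded below by a positive constant. So $J$ reaches $2J_0$ by some time $t_0+C_1$. Convexity then gives the claim with $c_1=J_0/C_1$.
\end{proof}

\subsection{Energy behind an undisturbed particle}

Let $[\bar v,\bar u]$ be a smooth solution of the Euler system, with the associated $\bar X$, $\bar S$, $\bar p$. We call the limit \emph{undisturbed} on a set $[0,t_1]\times\{m\ge m'\}$ if the following holds there:
\begin{itemize}
\item the approximate $v$ stay bounded above and away from zero;
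\item the approximate $[v,u]$ tend to $[\bar v,\bar u]$ in $L^2_{\rm loc}$, and their dissipation tends to zero;
\item $X=\bar X$ and $S=\bar S$.
\end{itemize}

\begin{Lemma}[{\bf Relative energy}]\label{Len}
Suppose the limit is undisturbed on $[0,t_1]\times\{m\ge m'\}$, and let $m_c>m'$. There is a function $\mathfrak e(t)\ge0$ with the following property. Let $U(t,x)$ be smooth and affine in $x$, with $U_t+UU_x=0$ and $U(t,-\frac14)\ge0$. Then
\[
E_U=\frac12\int_0^{m_c}\big(X_t-U(t,X)\big)^2\D m+\mathfrak e
\]
satisfies
\begin{equation}\label{en}
\frac{\D}{\D t}(E_U+D)\le C_\gamma|U_x|E_U+\big(\bar p\,|\bar u-U|\big)(t,m_c)
\end{equation}
in distributions on $[0,t_1)$. The initial value is $\int_0^{m_c}\big(\frac12(u_0-U)^2+e(v_0)\big)$.
\end{Lemma}

\begin{proof}
For $\nu>0$, with $U$ evaluated along particle paths,
\[
\Big(\frac{(u-U)^2}2+e\Big)_t+\big(P(u-U)\big)_m+\nu\frac{u_m^2}v=-U_x\big((u-U)^2+pv-\nu u_m\big).
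\]
Multiply by a cut--off that drops from $1$ to $0$ near $m_c$. Integrate, let $\nu\to0$, and then sharpen the cut--off. The left wall contributes $-PU$, which is non--positive in the limit by \eqref{pos}. The function $\mathfrak e$ is the weak limit of the internal energy plus the defect of the kinetic energy. It is independent of $U$ because $X$ converges strongly.
\end{proof}

\section{Energy cost of a supersonic front}\label{F}

\begin{Theorem}[{\bf Front estimate}]\label{TF}
There are $\ep_0>0$ and $k$, depending only on $\gamma$, such that the following holds for $0<\ep\le\ep_0$ and $K=\ep^{-k}$.

Let $[\bar\vr,\bar u]$ be a smooth solution of the Euler system on $[0,T]$, $T\le2$, with admissible data. Consider an inviscid limit whose admissible data coincide with those of $[\bar\vr,\bar u]$ on the right of a particle $m_0$. Use the same mass coordinate for both flows there, and let $m_1>m_0$ be an interior particle.

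Then there is a non--decreasing absolutely continuous function $\zeta:[0,T]\to[m_0,m_1]$ with $\zeta(0)=m_0$ such that, as long as $\zeta<m_1$:
\begin{itemize}
\item[{\bf (i)}] the limit is undisturbed on $[0,t]\times\{m\ge m'\}$ for every $m'>\zeta(t)$;
\item[{\bf (ii)}] in the sense of measures, with the barred quantities evaluated at $(t,\zeta(t))$,
\begin{equation}\label{front}
\D D\ge\frac{1-\ep}2\,\bar\vr\,\big(\bar v\dot\zeta-K\bar c\big)_+^3\,\D t .
\end{equation}
\end{itemize}
\end{Theorem}

Here $\bar v\dot\zeta$ is the speed of the front relative to the gas ahead of it. Integrated variables and weights with a solution dependent shift are familiar from the stability theory of viscous shocks \cite{MN,KV}. In the proof below, however, the solution is not compared with any shock profile.

\begin{proof}
The Navier--Stokes solutions with the data of $[\bar\vr,\bar u]$ converge to it, with all derivatives, on $[0,T]$. This is the standard inviscid limit for smooth flows: the $H^k$ estimates for the symmetrized system are uniform in $\nu$. Until Step 5, bars refer to these \emph{viscous} reference solutions.

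The symbol $C_\ep$ denotes a constant bounded by a power of $1/\ep$, the power depending only on $\gamma$. Constants in $O(\cdot)$ may depend on everything except $\nu$, and $\nu$ is always taken small.

\medskip\noindent{\bf Step 1: Potentials.}
For $m\ge m_0$ put
\[
w=u-\bar u,\qquad \phi=\frac{\Pi-\bar\Pi}\nu,\qquad I=\frac1\nu\int_0^t(p-\bar p),\qquad \psi=\phi-I .
\]
By \eqref{id},
\begin{equation}\label{pot}
\nu\phi_m=-w,\qquad v=\bar ve^{-\psi},\qquad I_t=\frac{\bar p}\nu\big(e^{\gamma\psi}-1\big),
\end{equation}
\begin{equation}\label{par}
\phi_t-I_t=\psi_t=\frac\nu v\phi_{mm}+\frac{\bar u_m}{\bar v}\big(1-e^\psi\big).
\end{equation}
Since $I_t$ has the sign of $\phi-I$,
\begin{equation}\label{relax}
|I(t,m)|\le\max_{t'\le t}|\phi(t',m)| .
\end{equation}
Define
\[
\Theta=\max\Big\{\frac{\phi}{\log(1/\ep)},\ \frac{-\phi}{\log4}\Big\},\qquad \bar a=\sqrt{\bar p/\bar v},\qquad \bar b=\sqrt{\bar p\bar v}.
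\]
Let $s$ solve $s_t+K\bar a s_m=0$ with $s(0,m)=m$, the coefficient being extended by reflection.

\medskip\noindent{\bf Step 2: Decay ahead of a level line.}
Let $\sigma\ge m_0$ and $\mathcal R=\{t\le t_1,\ s\ge\sigma\}$, where the left boundary of $\mathcal R$ does not pass $m_1$. \emph{Assume that $\Theta\le1$ in $\mathcal R$.} By \eqref{relax}, we then have $\ep/4\le v/\bar v\le4/\ep$ in $\mathcal R$. Put
\[
\Psi=\min\Big\{\frac{\bar b\,(s-\sigma)}{\nu s_m},\ 2\log\frac1\nu\Big\}.
\]
We call the set where the minimum is the first entry the \emph{strip}, and the rest of $\mathcal R$ the \emph{far zone}. The strip has width $O(\nu|\log\nu|)$, and in it
\[
\Psi_t=-\frac{K\bar p}\nu+O(|\log\nu|),\qquad \Psi_m=\frac{\bar b}\nu+O(|\log\nu|),\qquad \Psi_{mm}=O(1/\nu).
\]
In particular, $\Psi$ is non--increasing in time. We claim that
\begin{equation}\label{dec}
\sup_t\int_{\rm far}(w^2+\psi^2)+\iint_{\rm far}\nu w_m^2=O(\nu^7),\qquad
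\Theta\le e^{-\Psi},\qquad \int_0^t|I_t|\le\ep\quad\text{in }\mathcal R .
\end{equation}

The relative energy $\eta=\frac12w^2+e(v)-e(\bar v)+\bar p(v-\bar v)$ satisfies
\[
\eta_t+\big((P-\bar P)w\big)_m\le-\frac{\nu w_m^2}{2v}+O(\eta),\qquad
P-\bar P=p-\bar p-\frac{\nu w_m}v+O(\nu|\psi|).
\]
Also $|(p-\bar p)w|\le C_\ep\bar a\eta$. We multiply by the weight $\omega=(e^{2\Psi}-1)^2$. It vanishes on the left boundary, and its derivative in $\Psi$ obeys $\omega'^2/\omega\le8\omega'+16$. Using $\bar a\bar b=\bar p=\bar b^2/\bar v$ and Young's inequality, we obtain
\[
\frac{\D}{\D t}\int\omega\eta+\int\frac{\nu\omega w_m^2}{4v}\le
\int_{\rm strip}\frac{\bar p}\nu\Big[\Big(C_\ep-\frac K2\Big)\omega'+C_\ep\Big]\eta+O(1)\int\omega\eta .
\]
For $K\ge2C_\ep$ the first term on the right is at most $O(1/\nu)$. The initial value is zero, and $\omega\ge\nu^{-8}/2$ in the far zone. This proves the first claim in \eqref{dec}. By \eqref{pot}, it follows that $\|\phi(t)\|_{H^1({\rm far})}=O(\nu^{5/2})$. Hence $\Theta e^\Psi<1$ in the far zone.

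Suppose now that $\Gamma=\max_{\mathcal R}\Theta e^\Psi>1$. The maximum cannot be attained at $t=0$, on the left boundary, or in the far zone. So at some point of the open strip, one of the functions $\pm\phi$ touches $\Gamma'e^{-\Psi}$ from below, where $\Gamma'=\Gamma\log(1/\ep)$ or $\Gamma'=\Gamma\log4$. At this point
\[
\Big(\partial_t-\frac\nu v\partial_m^2\Big)(\pm\phi)\ge(K-C_\ep)\frac{\bar p}\nu\,\Gamma'e^{-\Psi}.
\]
On the other hand, \eqref{relax} and the monotonicity of $\Psi$ give $|\psi|\le C_\ep\Gamma e^{-\Psi}$. By \eqref{pot} and \eqref{par}, the left--hand side is then at most $C_\ep\bar p\,\Gamma e^{-\Psi}/\nu$. This is a contradiction if $K$ is a sufficiently large power of $1/\ep$.

Consequently $|I_t|\le C_\ep\bar p\,e^{-\Psi}/\nu$. In the strip this is at most $(2C_\ep/K)\,\partial_te^{-\Psi}$, and in the far zone it is $O(\nu)$. The last claim in \eqref{dec} follows.

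\medskip\noindent{\bf Step 3: The viscous front.}
Set
\[
\sigma(t)=\max\Big(\{m_0\}\cup\{s(t',m):\ t'\le t,\ m\ge m_0,\ \Theta(t',m)\ge1\}\Big).
\]
Define $\zeta_\nu$ by $s(t,\zeta_\nu(t))=\sigma(t)$, and stop it when it reaches $m_1$.

The function $\sigma$ is non--decreasing and right--continuous. Step 2, applied with $\sigma(t_1-)$, shows that it is also left--continuous. Thus $\zeta_\nu$ is continuous and increasing, and \eqref{dec} holds ahead of it. Near any time at which $\Theta<1$ on the front, $\sigma$ is constant and $\dot\zeta_\nu=K\bar a$.

\medskip\noindent{\bf Step 4: Dissipation.}
Put $r=e^{-\phi}$. Ahead of the front we have $\ep\le r\le4$, $\nu r_m=wr$ and $v=\bar vre^I$. For any constant $g>0$, expanding $\frac\nu r(w_m+gr_m)^2\ge0$ gives
\[
\bar ve^I\,\frac{\nu w_m^2}v=\frac{\nu w_m^2}r\ge-\big(gw^2+g^2w(r-2)\big)_m+g^2(r-2)w_m .
\]
We integrate over $t_1<t<t_2$ and $\zeta_\nu(t)<m<m_2$, where $m_2>m_1$ is a fixed interior particle. The boundary term at $m_2$ is $o(1)$ by \eqref{dec}. On the front, $|r-2|\le2$, and therefore
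\[
gw^2+g^2w(r-2)\ge-g^3 .
\]

To treat the last term, let $\mathcal G(r)=\frac12(r-1)(r-3)$. Since $w_m=(v-\bar v)_t$,
\[
(r-2)w_m=\big(\bar ve^I\mathcal G(r)\big)_t+\bar ve^I\big(r(r-2)-\mathcal G(r)\big)I_t+O(|\phi|+|I|).
\]
We integrate this in time for each particle separately. By \eqref{dec}, the particles not overtaken by time $t_2$, the values at $t_1$, and the last term together contribute $o(1)$.

Consider an overtaken particle. The term with $I_t$ is at most $C\ep\sup\bar v$. If $\Theta=1$ when the particle is overtaken, then $r\in\{\ep,4\}$ and $\mathcal G(r)\ge\frac32-2\ep$. The remaining overtaken particles have $\mathcal G\ge-\frac12$. By Step 3, their total mass is at most $\int K\bar a\,\D t$.

Let $v_-\le\bar v\le v_+$ and $\bar a\le a_+$ on $[t_1,t_2]\times[\zeta_\nu(t_1),\zeta_\nu(t_2)]$, and denote increments by square brackets. We conclude that
\begin{equation}\label{tang}
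e^\ep v_+[D]\ge g^2\Big(\big(\tfrac32v_--C\ep v_+\big)[\zeta_\nu]-3Kv_+a_+[t]\Big)-g^3[t]-o(1),
\end{equation}
where $o(1)$ is uniform in $t_1,t_2$ for fixed $g$.

\medskip\noindent{\bf Step 5: The limit.}
Since $D$ is bounded and $g$ is arbitrary, \eqref{tang} shows that $\zeta_\nu$ cannot advance by a fixed small amount in a time that tends to zero. So a subsequence converges uniformly to a continuous function $\zeta$. Assertion (i) follows from \eqref{dec} and the identity $S-\bar S=\nu\int_0^t\phi$.

Passing to the limit in \eqref{tang} and maximizing over $g$, we get
\[
e^\ep v_+[D]\ge\frac1{2[t]^2}\Big((v_--C\ep v_+)[\zeta]-2Kv_+a_+[t]\Big)_+^3 .
\]
Applied on fine partitions, this gives $\zeta\in W^{1,3}$. Now differentiate, note that $\bar v\bar a\le\bar c$, and rename $\ep$ and $K$. This yields \eqref{front}.
\end{proof}

\section{Construction of the initial data}\label{I}

By a smooth solution with vacuum we mean a smooth solution of the symmetric hyperbolic system for $[c,u]$, see \cite{MUK}. In the vacuum, $u$ solves the Burgers equation.

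\subsection{Building blocks}

Fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,0]$, $0<\chi<1$ on $(0,1)$, and $\chi=0$ on $[1,\infty)$, all of whose positive powers are smooth. Fix also a non--trivial $\chi_1\in C_c^\infty(0,1)$ with $\chi_1\ge0$. For $R_j=2j+1$ put
\[
f^0_j(z)=e^z\chi(z)\chi(-z-R_j)\big(1+a_j\chi_1(z)\big),\qquad f^0_B(z)=\chi(z-2)\chi(3-z),
\]
where $a_j$ is chosen so that $\int zf_j^0=0$. Since $\int_{-\infty}^1ze^z\,\D z=0$, the numbers $a_j$ are positive and bounded for large $j$. The supports of the profiles are $[-R_j-1,1]$ and $[2,3]$.

The next lemma is a simple case of the expanding solutions of Serre \cite{Ser} and Grassin \cite{Gra}.

\begin{Lemma}[{\bf Expanding block}]\label{Lbl}
Let $f^0$ be one of these profiles, and let $\kappa>0$ be small, independently of $j$. The Euler system with the time variable $\theta$ and the data $\vr=\kappa f^0$, $u=x$ at $\theta=1$ has a smooth solution for all $\theta\ge1$.

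Its particles can be labelled by a variable $z$ so that $\D m=\kappa f(z)\,\D z$ and
\begin{equation}\label{blk}
\|X/\theta-z\|_{C^k}+\|X_\theta-z\|_{C^k}+\|c\|_{C^k}\le C_k\kappa^\alpha\theta^{-\alpha_1},\qquad \alpha_1=\min\{1,\alpha\}.
\end{equation}
Here $f$ is the push--forward of $f^0$ under a diffeomorphism $Z$ with $\|Z-{\rm id}\|_{C^k}\le C_k\kappa^\alpha$. Outside the support of $f^0$ we have $Z={\rm id}$ and $X=\theta z$. Finally, $\int zf=\int zf^0$, and the centre of mass moves uniformly.
\end{Lemma}

\begin{proof}
In the variables $y=x/\theta$ and $\sigma=\log\theta$, the functions $w=u-y$ and $q=c/\alpha$ solve
\[
w_\sigma+w+ww_y+\alpha qq_y=0,\qquad q_\sigma+\alpha q+wq_y+\alpha qw_y=0 .
\]
The standard energy estimate reads
\[
\frac{\D}{\D\sigma}\|(w,q)\|_{H^k}\le\big(-\alpha_1+C_k\|(w,q)\|_{W^{1,\infty}}\big)\|(w,q)\|_{H^k}.
\]
The data are $O(\kappa^\alpha)$ in every $H^k$, uniformly in $j$. Taking first $k=2$ and then general $k$, we obtain a global solution with $\|(w,q)\|_{H^k}\le C_k\kappa^\alpha e^{-\alpha_1\sigma}$.

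The flow of $w$ therefore converges as $\sigma\to\infty$ to a map $Z$, whose value we take as the label. Outside the support, $w=0$. The last assertions follow from conservation of momentum.
\end{proof}

We denote the resulting profiles by $f_j$ and $f_B$. We fix $\kappa$ so small that
\begin{equation}\label{prof}
|e^{-z}f_j-1|+|f_j'/f_j-1|\le10^{-2}\quad\text{on }[-R_j+1,-1].
\end{equation}
Moreover, $f_j\le Ce^z$. On each interval $[-1,1-\eta]$, the functions $f_j$ are uniformly positive and have uniformly bounded derivatives.

\subsection{The chain}

A small $\beta>0$ will be fixed in Section \ref{C}, and after it a large $j_0$. For large $j$ set
\[
\mm_j=e^{-j^2},\qquad V_j=2^{-j},\qquad \Delta_j=e^{-j^{3/2}},\qquad \tau_j=\frac{\mm_j}{\kappa V_j^{1+1/\alpha}},
\]
\[
t_j=1+\sum_{i>j}\Delta_i,\qquad t_j'=t_{j-1}+\beta\Delta_j,\qquad t_j^*=t_j-\beta\Delta_{j+1}.
\]
Thus $\mm_{j+1}=e^{-R_j}\mm_j$, $t_{j-1}=t_j+\Delta_j$ and $t_j-1=o(\Delta_j)$.

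We first define an ideal pressureless flow
\[
X^*(t,\xi)=F(\xi)+(1-t)\xi .
\]
For $j\ge j_0$, \emph{stage $j$} is the interval of labels
\[
\xi=\xi_j+V_jz,\qquad -R_j-1\le z\le4 .
\]
The $\xi_j$ are chosen so that stage $j$ is adjacent on the left to stage $j-1$, and $\xi_j\searrow-\frac1{16}$. For large $j_0$, all stages lie in $(-\frac1{16},0)$.

Choose a smooth function $h\ge0$, with primitive $H(z)=\int_0^zh$, such that
\[
h=0\ \text{on }(-\infty,1],\qquad h\ge1\ \text{on }[2,4],\qquad h=1\ \text{on }[4,\infty),
\]
\[
H(z)=(1+\beta)z\quad\text{for }z\in[2,3]\cup\{4\}.
\]
Let $F=0$ for $\xi\le-\frac1{16}$, and let
\[
1+F'(\xi)=t_j+\Delta_jh(z)\quad\text{on stage }j .
\]
Continue $F$ affinely to the right of stage $j_0$. Since $\Delta_jV_j^{-k}\to0$ for every $k$, the function $F$ is smooth. We have
\begin{equation}\label{ideal}
X^*(t,\xi)-X^*(t,\xi_j)=V_j\big((t_j-t)z+\Delta_jH(z)\big)
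\end{equation}
on stage $j$, and also on the part of stage $j-1$ where $h=0$.

The labels $z\in[-R_j-1,1]$ form \emph{cloud $j$}, which focuses at time $t_j$. The labels $z\in[2,3]$ form \emph{buffer $j$}. It would focus on the same axis $X^*(\cdot,\xi_j)$ at time $t_j'$, slightly after cloud $j-1$ has focused.

We fill cloud $j$ and buffer $j$ with time--reversed copies of the blocks with the profiles $f_j$ and $f_B$. Precisely, the particle $z$ is placed at
\[
X^*(t,\xi_j)+V_j\tau_jX(\theta,z),\qquad \theta=\frac{t_j-t}{\tau_j}\quad\text{or}\quad\theta=\frac{t_j'-t}{\tau_j},\ \text{respectively},
\]
and the density is multiplied by $V_j^{1/\alpha}$. This is a symmetry of the Euler system. The mass elements become $\mm_jf_j\,\D z$ and $\mm_jf_B\,\D z$.

The data $[\vr_0,u_0]$ are the values of these blocks at $t=0$. Outside the blocks we set
\[
\vr_0=0,\qquad u_0(y)=-\chi_0(y)\,\xi,\qquad\text{where }y=X^*(0,\xi).
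\]
Here $\chi_0\in C_c^\infty(-\frac14,\frac14)$ equals $1$ on $[-\frac18,\frac18]$ and satisfies $y\chi_0'\le0$. On the half--line we add gas at rest with density $\vr_\infty\chi(2-x)$, where $\vr_\infty$ is so small that this gas stays smooth for $t\le2$.

We have $\tau_j=e^{-j^2+O(j)}$. Hence, by \eqref{blk}, $u_0$ and all positive powers of $\vr_0$ are smooth. In the vacuum, $u_0'\ge-1/(1+F')\ge-1$. The blocks and the free flight of the vacuum therefore combine to a smooth solution on $[0,1)$.

\subsection{Truncated data and reference solutions}

The \emph{$j$-th truncation} of the data is obtained by removing all gas on the left of buffer $j+1$ and continuing $F$ affinely there. Then $1+F'\ge t_j$ everywhere. So the truncation has a smooth solution on $[0,t_j-\tau_j]$, again composed of blocks and free flight. The truncations converge to the original data in $C^\infty$, together with all positive powers of the density.

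Now add a constant $\delta>0$ to the density; on the half--line add $\delta\chi(x-2)$. As $\delta\to0$, the sound speed converges in every $C^k$, because all positive powers of the density are smooth. Solutions of symmetric hyperbolic systems depend continuously on their data \cite{Kato}. We may therefore choose $0<\delta_n\le e^{-n^3}$ with the following property for every $j_0\le j\le n$:
\begin{quote}
The $j$-th truncation, with $\delta_n$ added, has a smooth solution on $[0,t_j-\tau_j]$. Its sound speed, velocity and particle paths are within $e^{-n^3}$ in $C^1$ of those for $\delta=0$.
\end{quote}
We call this solution \emph{reference $j$}. The data $[\vr_{0,n},u_{0,n}]$ are those of reference $n$. They are admissible. After decreasing $\delta_n$, they converge as stated in Theorem \ref{T1}.

\section{Chain of collisions}\label{C}

Fix $n$ and an inviscid limit with the data $[\vr_{0,n},u_{0,n}]$. It coincides with reference $n$ up to the time $t_n-\tau_n>1$. In particular, $D(1)=0$.

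For $j\le n$, the data agree with those of reference $j$ from the left end of buffer $j+1$ onwards. Let $\zeta_j$ be the corresponding front from Theorem \ref{TF}, with $\ep=j^{-2}$ and with $m_1$ on the right of all stages.

We say that cloud $j$ is \emph{intact} if $X$ and $S$ coincide with those of reference $j$, for $t\le t_j-\tau_j$, on all particles to the right of buffer $j+1$. Cloud $n$ is intact.

Below, $\nn$ denotes any quantity bounded by $Ce^{-cj^2}$, and $o(1)$ any quantity that tends to zero as $j\to\infty$. Both are uniform in $n$ and in the inviscid limit. Multiplication by powers of $j$, $1/V_j$, $1/\Delta_{j+1}$ or $e^{R_j}$ preserves $\nn$. After division by $\mm_j$, each of the following contributes only terms $\nn$ to our estimates:
\begin{itemize}
\item the added density $\delta_n$, and the reference pressure in the gaps between the blocks of stages $j-1$, $j$, $j+1$;
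\item the initial internal energy of the stages $i\ge j$, and the difference $X^0-X^*$ on their blocks.
\end{itemize}
By \emph{frame $j$} we mean the Galilean frame with the origin at $X^*(t,\xi_j)$.

\subsection{An intact cloud hits its neighbour}

Let $j<n$. Let $X^\sharp$ be the ideal flow of cloud $j$, extended affinely in $\xi$. Let $m_c$ be the particle with $z=\frac32$ in stage $j$, and put
\[
Q(t,m)=\int_m^{m_c}(X-X^\sharp)\,\D m' .
\]
Suppose that $m$ lies in cloud $j+1$ or in cloud $j$, and that $\zeta_j(t)<m_c$. By \eqref{id},
\begin{equation}\label{Q}
Q(t,m)=S(t,m)+\int_m^{m_c}(X^*-X^\sharp)\,\D m'+\mm_j\nn .
\end{equation}
The integral does not depend on time. So, by \eqref{pos}, \emph{$Q$ is non--decreasing in time up to the error $\mm_j\nn$.}

\begin{Lemma}[{\bf Ejected matter}]\label{L1}
There is $\varkappa>0$, independent of $\beta$, such that the following holds for small $\beta$ and large $j$. If cloud $j+1$ is intact, then it contains a particle $m_e$ such that
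\[
Q(t,m_e)\ge\tfrac12\varkappa\,\mm_{j+1}V_{j+1}\Delta_{j+1}\qquad\text{whenever }t\ge t_j^*\text{ and }\zeta_j(t)<m_c .
\]
\end{Lemma}

\begin{proof}
Apply Lemma \ref{Lex} to cloud $j+1$ in the units of Lemma \ref{Lbl}; the differential inequality is invariant under this scaling. Take $t_0=t_{j+1}-\tau_{j+1}$. At that time the cloud is in the state $\theta=1$. So the second formula in \eqref{A} bounds $J(t_0)$ independently of $j$ and $\beta$.

Now use frame $j+1$, with the units of mass, velocity and time $\mm_{j+1}$, $V_{j+1}$, $\Delta_{j+1}$. Let $z$ be the label of stage $j+1$, and let $t'=(t-t_{j+1})/\Delta_{j+1}$. The time $t_j^*$ corresponds to $t'=1-\beta$. Since $\tau_{j+1}\ll\Delta_{j+1}$, Lemma \ref{Lex} provides a particle $m_e$ with
\[
\varkappa(1-\beta)\le A(t_j^*,m_e)=S(t_j^*,m_e)-(1-\beta)\int_{m_e}^{m_+}z\,\D m+\nn .
\]
By \eqref{ideal}, $X^\sharp=(1-t')z+4\beta$. Hence $X^*-X^\sharp$ equals $-z-4\beta$ on cloud $j+1$, equals $\beta(z-4)$ on buffer $j+1$, and vanishes on cloud $j$. From \eqref{Q} and \eqref{pos} we obtain
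\[
Q(t,m_e)\ge\varkappa(1-\beta)-C\beta-\nn ,
\]
with $C$ independent of $\beta$.
\end{proof}

\subsection{A cloud that is hit collapses inelastically}

\begin{Lemma}[{\bf Total dissipation}]\label{L2}
Let $j<n$ be large, and let cloud $j+1$ be intact. Then $\zeta_j(t_j^*)<m_c$, and
\begin{equation}\label{tot}
D(t_j)\ge\mm_jV_j^2\Big(\frac12\int z^2f_j\,\D z-o(1)\Big).
\end{equation}
\end{Lemma}

\begin{proof}
We use frame $j$, the label $z$ of stage $j$, and the units $\mm_j$, $V_j$, $\Delta_{j+1}$. Write
\[
f=f_j,\qquad R=R_j,\qquad \theta=\frac{t_j-t}{\Delta_{j+1}},\qquad \sigma=-\log\theta .
\]
Then $X^\sharp=\theta z$. For $t\le t_j-e^{-j^2/2}$, estimate \eqref{blk} shows that on cloud $j$
\[
\bar X=\theta(z+\nn),\qquad \bar X_z=\theta(1+\nn),\qquad \bar X_t=-z+\nn,\qquad K\bar c=\nn .
\]
The same bound for $K\bar c$ holds on buffer $j+1$.

\medskip\noindent{\bf Step 1: Comparison with a single lump.}
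Let $M(z)$ be the total mass of the blocks with labels at most $z$. This includes all smaller stages. Define
\[
N(z)=\int_{z'\le z}(z-z')\,\D M,\qquad g=\frac NM,\qquad \bar z=z-g,
\]
\[
E(z)=\frac12\int_{z'\le z}(z'-\bar z)^2\,\D M,\qquad W=fg^3 .
\]
If this mass formed one lump, it would enter the gas at the relative speed $g$, and it would have dissipated the energy $E$. We have
\begin{equation}\label{calc}
\D\log N=\frac{\D z}g,\qquad \D E=\frac12fg^2\,\D z,\qquad \D\bar z=\frac{N\,\D M}{M^2}.
\end{equation}
The labels below $-R+1$ carry mass $O(e^{-R})$, and their second moment about $-R$ is $O(e^{-R})$. By \eqref{prof}, there is therefore a constant $C_0$ such that on $[-R+C_0,-1]$ the functions $M$, $N$, $E$, $W$ are comparable with $e^z$, and
\[
\tfrac12\le W'/W\le2 .
\]

From now on, $z=z(\sigma)$ denotes the larger of $-R+C_0$ and the label of the front $\zeta_j$. We fix $\eta>0$ and follow $z$ until it reaches $1-\eta$. Since $D(1)=0$, estimate \eqref{front} keeps the front in buffer $j+1$ up to $t=1$, at which time $\theta=1+o(1)$.

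Apply Lemma \ref{Len} with the constant $U=-\bar z$. This velocity is positive in the original frame, because all stages lie in $\{\xi<0\}$. Subtracting the undisturbed part, we find a constant $\nn_0$ of size $\nn$ such that
\begin{equation}\label{free}
\mathcal E:=E(z)-D+\nn_0\ \ge\ \frac12\int_{\text{labels}\le z}(X_t+\bar z)^2\,\D m\quad\text{for a.a. }t .
\end{equation}
By right--continuity, $\mathcal E\ge0$ at all times. With $\dot z=\D z/\D\sigma$, the front estimate becomes
\begin{equation}\label{fr2}
\D D\ge\frac{1-2\ep}2f\,(\dot z-\nn)_+^3\,\D\sigma\ge(1-2\ep)f\Big(\frac32g^2(\dot z-\nn)-g^3\Big)\D\sigma .
\end{equation}

\medskip\noindent{\bf Step 2: A Lyapunov function.}
Let $\Lambda=\log(\theta N(z))$. By \eqref{calc} and \eqref{fr2},
\[
\D\mathcal E+W\,\D\Lambda\le3\ep W\,\D\log N .
\]
Therefore
\begin{equation}\label{Ly}
L=\Lambda+\frac{\mathcal E}W-3\ep\log N\qquad\text{satisfies}\qquad \D L\le-\frac{\mathcal E}W\,\D\log W .
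\end{equation}
Note that $\ep|\log N|\le C/j$.

We first bound $L$ from above. By \eqref{free}, $D\le Ce^z$. So the first inequality in \eqref{fr2} shows that crossing a unit interval of labels takes a $\sigma$--time of at least $c$. At $t=t_j^*$ we have $\theta=\beta$, and consequently
\[
z\le-R+C,\qquad L\le-R+C\qquad\text{at }t=t_j^* .
\]
This proves the first assertion of the lemma.

Next we bound $L$ from below. Particles behind the front lie on its left, so
\begin{equation}\label{kin}
Q(t,m)\le\theta N(z)+\nn .
\end{equation}
Lemma \ref{L1} then gives $\Lambda\ge-R-C$, and hence $L\ge-R-C$, for $t\ge t_j^*$. In particular, the front reaches $1-\eta$ while $\theta\ge ce^{-R}$. This lies within the time range of our estimates on the reference solution.

\medskip\noindent{\bf Step 3: A window in which the motion is sticky.}
While $z$ runs from $-R+C$ to $-1$, the function $L$ is non--increasing and drops by at most $C$. Put $\ell=\log R$. There is an interval $[z_1-1,z_2]$ in this range, with $z_2=z_1+\ell$, over which $L$ drops by at most $C\ell/R$. By \eqref{Ly}, $\int(\mathcal E/W)\,\D z\le C\ell/R$ over this interval.

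We also have $\D(\mathcal E/W)\le C\,\D z$. It follows that
\begin{equation}\label{win}
\frac{\mathcal E}W\le C\Big(\frac\ell R\Big)^{1/2},\qquad \theta N=P_0(1+o(1))
\end{equation}
while $z$ runs from $z_1$ to $z_2$, for some constant $P_0\ge ce^{-R}$. The duration of this window in $\sigma$ is at most $C\ell$. We mark the values at its two ends by the indices $1$ and $2$.

Let $Q_1(t)$ be the value of $Q$ at the particle $z_1$. At the beginning of the window, $Q_1=\nn$. By \eqref{free}, within the window
\[
\frac{\D Q_1}{\D t}=\int_{z_1}^z(X_t+z')\,\D m+\nn=M_1(\bar z-\bar z_1)+O\big(\sqrt{\mathcal EM}\big)+\nn .
\]
Here $\D t=\theta\,\D\sigma$. By \eqref{win}, the integral of the error terms is at most $C\ell(\ell/R)^{1/4}P_0=o(P_0)$. Integration by parts, \eqref{calc} and \eqref{win} show that the main term contributes
\[
M_1\int(\theta-\theta_2)\,\D\bar z=(1+o(1))P_0\Big(1-\frac{M_1}{M_2}\Big)-O(\ell e^{-\ell}P_0)=(1+o(1))P_0 .
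\]
Thus $Q_1\ge(1-o(1))P_0$ at the end of the window.

\medskip\noindent{\bf Step 4: The motion stays sticky.}
By \eqref{Q}, this lower bound persists. Then \eqref{kin} yields $\Lambda\ge\log P_0-o(1)$ at all later times. On the other hand, $L\le\log P_0+o(1)$ at the end of the window.

So, for a suitable constant $\epsilon_j=o(1)$, the function $Y=L-\log P_0+\epsilon_j$ satisfies $Y\ge\mathcal E/W\ge0$, and it starts from $o(1)$. By \eqref{Ly}, it does not increase until $z=-1$. After that, $\D Y\le C_\eta Y\,\D z$.

Hence $\mathcal E=o(1)$ when $z=1-\eta$. This means that $D(t_j)\ge E(1-\eta)-o(1)$. Since $\int zf=0$,
\[
E(1-\eta)=\frac12\int z^2f\,\D z+O(\eta)+o(1).
\]
As $\eta>0$ was arbitrary, \eqref{tot} follows.
\end{proof}

\subsection{The buffer stops a collapsed cloud}

\begin{Lemma}[{\bf Shielding}]\label{L3}
Let $j_0<j<n$. If \eqref{tot} holds, then cloud $j-1$ is intact.
\end{Lemma}

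\begin{proof}
We use frame $j$ and the units $\mm_j$, $V_j$, $\Delta_j$. Put $t'=(t-t_j)/\Delta_j$, so that $t=1$ corresponds to $t'=-o(1)$. On buffer $j$, reference $j-1$ satisfies
\[
\bar X=(1+\beta-t')(z+\nn)\ \text{in }C^1_z,\qquad \bar X_t=-z+\nn,\qquad K\bar c=\nn .
\]
The front $\zeta_{j-1}$ starts at $z=2$. Since $D(1)=0$, its label at $t=1$ is $2+\nn$. By \eqref{front}, crossing a fixed closed subinterval of $(2,3)$ in a time $h\le2$ costs at least the energy $c/h^2$.

We apply Lemma \ref{Len} with the cut at $z=\frac72$, for as long as the front remains in the buffer. With $U=0$ in the present frame, it gives
\begin{equation}\label{b1}
E_0+D\le\frac12\int z^2f_j\,\D z+\frac12\int z^2f_B\,\D z+o(1).
\end{equation}
In particular, $D$ is bounded. Choose a Lebesgue time $s$ with $0<t'<1/j$. At that time the label of the front is $2+o(1)$.

The velocity is bounded in $L^2(\D m)$ by \eqref{b1}. Hence $X(s)=X(1)+o(1)$ in $L^2(\D m)$ on the left of the cut. Recall that $t_j-1=o(\Delta_j)$, and that $F'=o(\Delta_j)$ on cloud $j$ and on all smaller stages. By \eqref{ideal},
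\[
X(s)=(1+\beta)\,z\,\mathbf 1_{\rm buffer}+o(1)\quad\text{in }L^2(\D m).
\]
Moreover, $X_t(s)=-z+\nn$ on the buffer, except on a set of mass $o(1)$.

Now take $U=-x/(1+\beta-t')$, which is positive at the left wall. By \eqref{b1} and \eqref{tot},
\[
E_U(s)=E_0(s)-\int X_tU\,\D m+\frac12\int U^2\,\D m=E_0(s)-\frac12\int z^2f_B\,\D z+o(1)=o(1).
\]
For $t'\le1$ we have $|U_x|\le1/\beta$. So \eqref{en} and Gronwall's lemma give $D(t)-D(s)=o(1)$. This is not enough energy to cross the interval $[\frac94,\frac{11}4]$. The front therefore stays in the buffer until $t_{j-1}-\tau_{j-1}$.
\end{proof}

\subsection{The outcome depends on parity}

Let $x_j$ be the ideal position of the left end of cloud $j$ at the time $t_j^*$. Define
\[
\Phi_j[\vr]=\int_{-1/4}^{1/4}(x-x_j)_+\,\vr(t_j^*,x)\,\D x .
\]
Let $\bar\Phi_j$ be its value on the solution of the $j$-th truncation with $\delta=0$, and put
\[
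d_j=\tfrac1{20}\varkappa\,\mm_{j+1}V_{j+1}\Delta_{j+1}.
\]
Neither number depends on $n$.

\begin{Proposition}[{\bf Alternation}]\label{Palt}
For suitable $\beta$ and $j_0$ there are $\bar\nu_n\searrow0$ such that the following holds. If $j_0<j<n$ and $0<\nu\le\bar\nu_n$, then the solution of \eqref{1D} with the data $[\vr_{0,n},u_{0,n}]$ satisfies
\[
\Phi_j\le\bar\Phi_j+d_j\quad\text{if }n-j\text{ is even},\qquad
\Phi_j\ge\bar\Phi_j+2d_j\quad\text{if }n-j\text{ is odd}.
\]
\end{Proposition}

\begin{proof}
Consider first an inviscid limit. Cloud $n$ is intact. By Lemmas \ref{L2} and \ref{L3}, so are the clouds $n-2,n-4,\dots$

If $n-j$ is even, cloud $j$ is intact. All smaller stages then lie on the left of $x_j+\nn$ at the time $t_j^*$. Hence $\Phi_j=\bar\Phi_j+\mm_j\nn$.

If $n-j$ is odd, cloud $j+1$ is intact. By Lemma \ref{L2}, the particles beyond $m_c$ are undisturbed at $t_j^*$. Use $(X-x_j)_+\ge X-x_j$ on $[m_e,m_c]$, and discard the particles below $m_e$. In the units of Lemma \ref{L1}, $X^\sharp-x_j=\beta(z-4)$ on stage $j+1$ at this time. Therefore
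\[
\Phi_j-\bar\Phi_j\ge Q(t_j^*,m_e)-C\beta-\nn\ge\frac\varkappa4 ,
\]
provided $\beta$ is small and $j$ is large.

In both cases the asserted inequality holds strictly for every inviscid limit. The functionals $\Phi_j$ are continuous under the convergence described in Section \ref{L}. For each $n$, a compactness argument now provides $\bar\nu_n$.
\end{proof}

\section{Proof of the main results}\label{P}

On the torus we take $\mathcal I=[-\frac14,\frac14]$, reflect, and extend trivially in the remaining variables. Given $T>1$, fix $j>j_0$ with $t_j^*<T$, and write $\Phi=\Phi_j$.

Along a generating sequence, the energy bound and the equation of continuity show that the densities converge in $C_{\rm weak}([0,T];L^\gamma)$. Their limit is the expected density of the Young measure. So $\Phi$ passes to the limit.

\begin{Lemma}[{\bf Stability at fixed viscosity}]\label{Lst}
Let $\mathcal I$ be bounded and let $\nu>0$ be fixed. On uniformly bounded sets of admissible data, $\Phi$ is a Lipschitz function of $[\vr_0,u_0]$ in the supremum norm. The constant does not depend on $\inf\vr_0$.
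\end{Lemma}

\begin{proof}
Label the particles by their initial position $y$. Identity \eqref{vir} with $\chi=1$ bounds $\Pi$. By \eqref{id},
\[
\nu\log X_y=\int_0^tp-\Pi,\qquad p=(\vr_0/X_y)^\gamma .
\]
Hence $X_y$ is bounded below. It follows that $p$ is bounded, and then that $X_y$ is bounded above. The dissipation bounds $u$ in $L^2_tH^1_y$.

Take two solutions whose data are at distance $\delta$, and let $Y$ be the difference of their paths. Subtract the equations $\vr_0(X_t-u_0)+\Pi_y=0$ and multiply by $Y$. The monotonicity of the logarithm and Poincar\'e's inequality give
\[
\frac{\D}{\D t}\int\vr_0^{(1)}Y^2\,\D y+c\|Y_y\|_{L^2}^2\le C\int_0^t\|Y_y\|_{L^2}^2+C\delta^2\big(1+\|u^{(2)}\|_{L^2}^2\big).
\]
By Gronwall's lemma, $\sup_t\int\vr_0^{(1)}Y^2\,\D y\le C\delta^2$. It remains to note that $\Phi=\int(X(t_j^*,y)-x_j)_+\vr_0\,\D y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
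(i) Decrease $\bar\nu_n$ so that, on $[0,1]$, the viscous solution is uniformly within $1/n$ of reference $n$. By continuous dependence, these references converge on compact subsets of $[0,1)$ to the smooth solution constructed in Section \ref{I}.

(ii) By Proposition \ref{Palt}, the values of $\Phi$ on the expected densities of $\mathcal V^0$ and $\mathcal V^1$ differ by at least $d_j$. The densities are weakly continuous in time, so they differ on a set of positive measure. The expected momentum determines the expected density through the equation of continuity. Hence the momenta differ as well.

(iii) Let $\Phi^*\in(\bar\Phi_j+d_j,\bar\Phi_j+2d_j)$ and take $\nu=\bar\nu_{n+1}$. By Proposition \ref{Palt} and Lemma \ref{Lst}, some convex combination of the $n$-th and the $(n+1)$-th data gives $\Phi=\Phi^*$. These combinations converge in $C^\infty$. A subsequence of the corresponding solutions generates a viscosity solution with $\Phi=\Phi^*$.
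\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\Phi(n,\nu)$ for the value obtained from the $n$-th data with the viscosity $\nu$. By Lemma \ref{Lst}, the limit $\Phi(\infty,\nu)=\lim_n\Phi(n,\nu)$ exists. Choose $\nu_k'\searrow0$ such that $\Phi(\infty,\nu_k')$ converges, say to $\Phi^*$.

By Proposition \ref{Palt}, for at least one parity of $n$ we have
\[
|\Phi(n,\nu)-\Phi^*|\ge\frac{d_j}2\qquad\text{for all }n>j\text{ of this parity and all }\nu\le\bar\nu_n .
\]
Choose increasing $n_k$ of this parity with $\Phi(n_k,\nu_k')\to\Phi^*$. Then choose $\nu_k\searrow0$ with $\nu_k<\min\{\bar\nu_{n_k},\nu_k'\}$. Define
\[
2\Big(1-\frac1d\Big)\mu_k=\nu_k,\qquad 2\Big(1-\frac1d\Big)\mu_k'=\nu_k',\qquad \lambda_k=\nu_k'-\nu_k .
\]
Finally, pass to a subsequence along which the solutions generate Young measures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $\mathcal I=[-\frac14,\infty)$ and reflect. We use the following case of \cite[Theorem 8.1]{CP}. Let smooth data with positive density and the end states $[\vr_\infty,0]$ converge, and suppose that their relative energy and the quantities
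\[
\int\vr_0|u_0|\,\D x,\qquad \nu^2\int\frac{|\vr_{0,x}|^2}{\vr_0^3}\,\D x
\]
stay bounded as $\nu\to0$. Then, along a subsequence, the densities and momenta converge almost everywhere to a finite energy entropy solution.

These hypotheses hold for our data if $\nu_n\le\bar\nu_n$ is chosen small enough. Apply the theorem separately to even and to odd $n$. The two limits differ by Proposition \ref{Palt}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The subsequence principle of \cite[Section 3.4]{FLSS} states that an equi--integrable sequence has a subsequence all of whose further subsequences are S--convergent to one and the same Young measure. Apply it to the even and to the odd solutions in Theorem \ref{T1}. This gives two families with limits $\mathcal V^0\ne\mathcal V^1$.

Merge them into one sequence, skipping terms so that the indices increase. If the second family appears with asymptotic frequency $\vartheta$, the S--limit is $(1-\vartheta)\mathcal V^0+\vartheta\mathcal V^1$. If the two families alternate in blocks of rapidly growing length, there is no S--limit. Replacing the $n$-th solution by a numerical one at $L^1$--distance at most $1/n$ changes neither conclusion.
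\end{proof}

\section{Conclusion}

Physical viscosity is not a selection principle for the isentropic Euler system, even for smooth one--dimensional data. The limit may depend on perturbations of the data that vanish in $C^\infty$. For a fixed approximation of the data, it may depend on the shear and on the bulk viscosities. The density and the momentum are affected, and averaging does not remove the dependence.

Our results have the following limitations.
\begin{itemize}
\item The limit data contain vacuum, although all approximate data have positive density. We have no example with smooth limit data whose density is bounded away from zero.
\item The data are approximated, as the definition of a viscosity solution permits. We do not decide whether the Navier--Stokes solutions with the exactly unperturbed data converge as $\nu\to0$.
\item The example gives several limits, not oscillations. It does not decide whether a multidimensional viscosity solution can fail to be a weak solution.
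\end{itemize}

\end{document}
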